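# Rational functions over ℚ are at most 16-to-1 outside a finite set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Zieve's conjecture that every nonconstant $f\in\mathbb Q(x)$ is at most $16$-to-$1$ on $\mathbb Q$ over all but finitely many values. For arbitrary maps of curves over $\mathbb Q$ the bound is $32$. Both constants are sharp. Over any number field we obtain a bound depending only on its degree. The main step is a structure theorem for the factors of genus at most one in tensor powers of a function field. It follows from the Riemann–Hurwitz formula and an isoperimetric inequality.

## 1. Introduction

Curves are smooth, projective and geometrically irreducible over a subfield of $\mathbb C$. Maps between curves are nonconstant, and $\chi=2-2g$.

By Faltings' theorem [Fa], the rational solutions of $f(x)=g(y)$ are governed by the factors of genus at most one of a tensor product $L\otimes_{\mathbb C(t)}M$. Much is known when this tensor product is a field. Larsen and Shi [LS] show that if it has genus zero, then $L$ or $M$ has at most four branch points. Pakovich [P1, P2] gives lower bounds for its genus, and Kallal, Lipman and Wang [KLW] treat rational functions of large degree.

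Much less is known when the tensor product is not a field. The basic example is a tensor power $L^{\otimes k}$, which governs the equations $f(x_1)=\dots=f(x_k)$. The central problem here is the following.

**Conjecture** (Zieve; see [NZ, §1]). *Every nonconstant $f\in\mathbb Q(x)$ is at most $16$-to-$1$ on $\mathbb Q$ over all but finitely many values.*

### Previous results

For isogenies of elliptic curves, the corresponding statements are the theorems of Mazur [Ma] and Merel [Me]. For polynomials, Avanzi and Zannier [AZ] analysed $f(x)=f(y)$, and Carney, Hortsch and Zieve have announced the bound $6$ over $\mathbb Q$.

For rational functions, a 2017 abstract of Neftin [N] reports joint work with Do, Segol and Zieve (see also [S]). It states the conjecture with the constant $32$ and announces a proof in sufficiently large degree. We have not seen that work. In 2024, Neftin and Zieve [NZ] recorded the bound $16$ as a conjecture. In August 2026, Corvaja and Zannier [CZ, §1] described the existence of any bound depending only on the number field as a problem still under study.

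### New results

**Theorem A.** *Let $f:X\to Z$ be a map of curves over $\mathbb Q$. All but finitely many $z\in Z(\mathbb Q)$ have at most $32$ preimages in $X(\mathbb Q)$, and at most $16$ if $X$ has genus zero. Both constants are best possible. In particular, Zieve's conjecture is true.*

Let $\tau(D)$ be the largest order of the torsion group of an elliptic curve over a number field of degree at most $D$. It is finite by [Me], and $\tau(1)=16$ by [Ma]. Let $q(D)$ be the largest $q$ with $\varphi(q)\le 2D$. Put
$$c(D)=\max\{6\tau(D),\,2q(D),\,504D\}.$$

**Theorem B.** *Let $f:X\to Z$ be a map of curves over a number field $K$ of degree at most $D$.*

1. *All but finitely many $z\in Z(K)$ have at most $c(D)$ preimages in $X(K)$.*
2. *If $X=\mathbb P^1$, there is a single finite set $\Sigma\subset Z(\overline K)$ with the following property. For every $K'\supseteq K$ with $[K':\mathbb Q]\le D$, every $z\notin\Sigma$ has at most $c(D)$ preimages in $X(K')$.*

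To state the underlying geometric theorem, define a *system of length $k\ge2$* over $K$ to be a map $f:X\to Z$ together with distinct maps $a_1,\dots,a_k:C\to X$, all over $K$, such that
$$f a_1=\dots=f a_k=:F .$$
We write $n=\deg f$ and $d=\deg a_i$. The system is *minimal* if:

- **(M1)** the fields $a_i^*K(X)$ generate $K(C)$;
- **(M2)** every $u\in K(X)$ with $ua_1=\dots=ua_k$ lies in $K(Z)$.

Condition (M1) says that $K(C)$ is a factor of the $k$-th tensor power of $K(X)$ over $K(Z)$.

Every system has a *minimal reduction* with the same $X$ and $k$. To obtain it, replace $K(C)$ by the field generated in (M1), and $K(Z)$ by the field of all $u$ as in (M2). Minimality is preserved by extending $K$, since the latter field is the kernel of a $K(Z)$-linear map.

We call $f$, or the system, *special* if the Galois closure of $f$ over $\mathbb C$ has genus at most one. Power maps, Chebyshev polynomials and Lattès maps are special.

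**Theorem C.** *Consider a minimal system over $\mathbb C$ that is not special, and let $g$ be the genus of $C$.*

1. *If $g\le1$, then $k\le40$. This is best possible.*
2. *If $g\ge1$, then $k\le168+252(g-1)/d$.*
3. *If $X=\mathbb P^1$, then the gonality of $C$ is at least $k/252$.*

The method also shows that the Larsen–Shi phenomenon persists when the tensor product is not a field. We do not claim that the constant here is optimal.

**Theorem D.** *Let $L,M$ be finite extensions of $\mathbb C(t)$ in a common field, with $L\cap M=\mathbb C(t)$ and $[L:\mathbb C(t)]\le[M:\mathbb C(t)]$. If $LM$ has genus at most one, then $L$ is ramified over at most $11$ places of $\mathbb C(t)$.*

### Method

Counting fixed points in the Riemann–Hurwitz formula is standard in the genus zero problem [GT]. The role of special maps is emphasized in [P1].

Our new ingredient is a lower bound for the *difference* between the fixed point ratios in two permutation actions. It needs no primitivity hypothesis, so $f$ may decompose in any way. Its proof is an "atom" argument in the style of Watkins [W] and Hamidoune [H]; see [WZ] for a related bipartite version. We use neither the classification of finite simple groups nor a computer.

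## 2. The graph of a system

Fix a minimal system over $K$. Let $\Omega$ be the Galois closure of $K(X)/K(Z)$, with group $\widehat G$. Let $V$ and $W$ be the sets of $K(Z)$-embeddings of $K(X)$ and $K(C)$ into $\Omega$. Then $|V|=n$, and $|W|=nd$ by (M1). The geometric monodromy group $G\le\widehat G$ acts faithfully and transitively on each set.

Each $a_i$ induces a $\widehat G$-equivariant map $a_i:W\to V$. Form a bipartite graph by joining each $w\in W$ to the $k$ distinct points $a_1(w),\dots,a_k(w)$.

*This graph is connected.* Its set of components is a quotient of the $\widehat G$-set $V$, so it corresponds to a field between $K(Z)$ and $K(X)$. All the $a_i^*$ agree on that field, which therefore equals $K(Z)$ by (M2).

Give each point of $V$ mass $1$ and each point of $W$ mass $1/d$. Write $\|S\|$ for the mass of a set $S$ and $N(S)$ for its set of neighbours. Both $V$ and $W$ have mass $n$, and the neighbourhood of every vertex has mass $k$.

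Call $(T,U)$ a *separated pair* if $T\subset V$ and $U\subset W$ are nonempty and no edge joins them. Put
$$\kappa=\min\bigl(n-\|T\|-\|U\|\bigr),$$
the minimum being over separated pairs. If there are none, then $n=k$ and we put $\kappa=k$.

A *block* is a subset of $V$ or of $W$ whose $\widehat G$-translates partition that set.

**Lemma 1.** *We have $\kappa\ge k/2$ and $\kappa\ge2k-n$. If separated pairs exist, there are a block $B$ and an integer $s\ge2$ such that every vertex on the side opposite to $B$ is adjacent to exactly $s$ translates of $B$, and*
$$\kappa=(s-1)\|B\|,\qquad k\le\|N(B)\|=s\|B\|.$$

*Proof.* We may assume that separated pairs exist. Each has $\|T\|,\|U\|\le n-k$, so $\kappa\ge2k-n$.

Call a separated pair *optimal* if it attains $\kappa$. Among all members of optimal pairs, choose one, $B$, of least mass. The argument is symmetric in the two sides, so suppose that $B=T$ for an optimal pair $(T,U)$. Then $\|T\|\le\|U\|$.

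Let $(T',U')$ be a translate of $(T,U)$ with $T\cap T'\ne\emptyset$. The pair $(T\cap T',U\cup U')$ is separated, so
$$\|U\cup U'\|<\|T\|+\|U\|\le2\|U\|.$$
Hence $U\cap U'\neq\emptyset$, and $(T\cup T',U\cap U')$ is also separated. The total masses of these two new pairs add up to $2(\|T\|+\|U\|)$, so both are optimal. The choice of $T$ now gives $T\cap T'=T$. Thus $T$ is a block.

By transitivity, all $w\in W$ are adjacent to the same number $s$ of translates of $T$. Since $T\ne V$ and the graph is connected, $s\ge2$. Summing $\|N(T')\|$ over the $n/\|T\|$ translates $T'$ gives $sn$. Hence $\|N(T)\|=s\|T\|$, and this is at least $k$.

Optimality gives $U=W\setminus N(T)$. Therefore $\kappa=(s-1)\|T\|\ge k(s-1)/s\ge k/2$. ∎

## 3. Proof of Theorem C

For $\gamma\in G$, let $V^\gamma$ and $W^\gamma$ be its fixed sets, and put
$$\Phi(\gamma)=\|V^\gamma\|-\|W^\gamma\|.$$
If $\gamma$ fixes $w\in W$, it fixes every neighbour of $w$. So if $\gamma\ne1$ and $W^\gamma\ne\emptyset$, the pair $(V\setminus V^\gamma,W^\gamma)$ is separated. Consequently
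$$\Phi(\gamma)\ge\kappa\quad\text{if }\gamma\ne1\text{ and }W^\gamma\neq\emptyset. \tag{1}$$
Also $\Phi(1)=0$, and $\Phi(\gamma)=|V^\gamma|$ if $W^\gamma=\emptyset$. In particular $\Phi\ge0$.

By (M1), $f$ and $F$ have the same branch points. Sums over $z$ below run over these points. Let $\sigma_z\in G$ generate an inertia group over $z$, and let $o_z\ge2$ be its order. Let $\rho_z$ be the length of its shortest cycle on $W$, which is the least ramification index of $F$ over $z$. Then $\rho_z\mid o_z$. Put
$$\varepsilon=\sum_z\Bigl(\frac1{\rho_z}-\frac1{o_z}\Bigr).$$

The number of cycles of a permutation is the average number of fixed points of its powers. Subtracting $1/d$ times the Riemann–Hurwitz formula for $F$ from that for $f$ therefore gives
$$\sum_z\frac1{o_z}\sum_{j\bmod o_z}\Phi(\sigma_z^j)=\chi(X)-\frac{\chi(C)}d. \tag{2}$$
Applying (1) to the nonzero residues $j$ divisible by $\rho_z$, we get
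$$\kappa\varepsilon\le\chi(X)-\chi(C)/d. \tag{3}$$

The Riemann–Hurwitz formula for $F$ also gives
$$\frac{\chi(C)}{nd}\le\chi(Z)-\sum_z\Bigl(1-\frac1{\rho_z}\Bigr). \tag{4}$$
This inequality is strict if $\varepsilon>0$, because $G$ is faithful on $W$.

Now assume that the system is not special. Hurwitz's $84(g-1)$ theorem, applied to the Galois closure $\widetilde X$ of $f$, gives
$$\chi(Z)-\sum_z\Bigl(1-\frac1{o_z}\Bigr)=\frac{\chi(\widetilde X)}{|G|}\le-\frac1{42}. \tag{5}$$
Combining (4) and (5),
$$\frac1{42}\le\varepsilon-\frac{\chi(C)}{nd}. \tag{6}$$

**Proposition 2.** *Suppose that a minimal system is not special, that $g(C)\le1$, and that $k\ge17$. Then $X$ and $Z$ have genus zero and $f$ has exactly three branch points. The numbers $\rho_z$ are $2,3,\rho$ with $\rho\in\{3,4,5\}$. Moreover $\varepsilon\ge1/(2\rho)$ and $k\le8\rho$.*

*Proof.* By (6), $\varepsilon>0$. By (3), $X$ has genus zero, hence so does $Z$, and $\kappa\varepsilon\le2$.

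Suppose $\rho_z<o_z$, as happens for at least one $z$. Then $\varepsilon\ge1/(2\rho_z)$, so $k\le2\kappa\le8\rho_z$ and $\rho_z\ge3$. It follows that $\rho_z\ge2$ for every $z$, and that $\rho_z=2$ implies $o_z=2$.

By (4) and (5),
$$\sum_z(1-1/\rho_z)<2<\sum_z(1-1/o_z).$$
The first inequality allows at most three branch points. The second then forces exactly three, with at most one $o_z$ equal to $2$. So at most one $\rho_z$ equals $2$, and the first inequality leaves only $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$. The last two assertions follow because $\rho_z\le\rho$. ∎

**Part (1).** The bound follows from Proposition 2.

For sharpness, let $\theta:\mathbb P^1\to\mathbb P^1$ be the quotient by the icosahedral group $A_5$, with $0$ and $\infty$ opposite vertices. Put $f(u)=\theta(u^2)$. Its inertia orders are $2,3,10$, so it is not special.

The stabilizer $J$ of $\{0,\infty\}$ is a maximal subgroup of $A_5$ of order $10$. It lifts through $u\mapsto u^2$ to a group $J'$ of $20$ Möbius transformations preserving $f$. Choose $\gamma\in A_5\setminus J$, and let $C$ be the curve
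$$v^2=\gamma(u^2).$$
The pair $\gamma^{-1}\{0,\infty\}$ is disjoint from $\{0,\infty\}$. So $C$ is a double cover of the $u$-line with four branch points, and has genus one.

The $40$ functions $\phi(u),\phi(v)$ with $\phi\in J'$ are distinct and form a system satisfying (M1). A function as in (M2) has the form $h(u^2)$ with $h$ invariant under $\langle J,\gamma\rangle=A_5$. So (M2) holds too.

**Part (2).** By (3), (6), Lemma 1 and the inequality $n\ge k$,
$$\frac1{42}\le\frac2k\Bigl(2+\frac{2g-2}d\Bigr)+\frac{2g-2}{kd}.$$
This is the stated bound.

**Part (3).** By part (1) we may assume $g\ge1$. Let $u\in\mathbb C(C)$ be nonconstant of degree $e$. Put $E_0=\mathbb C(u)$ and $E_j=E_{j-1}(a_j)$, so that $E_k=\mathbb C(C)$. Let $g_j$ be the genus of $E_j$, and put $m_j=[E_j:E_{j-1}]$ and $e_j=[\mathbb C(C):E_j]$.

The Castelnuovo–Severi inequality for the subfields $E_{j-1}$ and $\mathbb C(a_j)$ of $E_j$ states that
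$$g_j\le m_jg_{j-1}+(m_j-1)(d/e_j-1).$$
Equivalently, $e_j(g_j-1)\le e_{j-1}(g_{j-1}-1)+(m_j-1)d$. Since $\prod m_j=e$, summing gives
$$g-1\le d\sum_j(m_j-1)\le d(e-1).$$
Part (2) now gives $k\le252e$. ∎

## 4. Special systems over number fields

We use the following standard facts.

- A finite subgroup of $\mathrm{PGL}_2(\mathbb C)$ is cyclic, dihedral, $A_4$, $S_4$ or $A_5$.
- A finite subgroup of $\mathrm{PGL}_2(\mathbb R)$ is cyclic or dihedral.
- If $\mathrm{PGL}_2(K)$ has an element of order $q$, then $2\cos(2\pi/q)\in K$, so $\varphi(q)\le2[K:\mathbb Q]$. For $K=\mathbb Q$ this means $q\in\{1,2,3,4,6\}$.

**Proposition 3.** *Consider a special minimal system over a number field $K$ of degree at most $D$, with $C(K)\ne\emptyset$. Then $k\le\max\{6\tau(D),2q(D)\}$. If $K=\mathbb Q$, then $k\le32$, and $k\le16$ when $X$ has genus zero.*

*Proof.* Over $\mathbb C$, choose a map $\pi:\widetilde X\to C$ over $Z$ from the Galois closure. In particular $g(C)\le1$. Identify $G$ with $\mathrm{Aut}(\widetilde X/Z)$, and let $H\le G$ be the group of the Galois cover $a_1\pi$. Then $H$ contains no nontrivial normal subgroup of $G$. We have $a_i\pi=a_1\pi\gamma_i$ for elements $\gamma_i\in G$ lying in distinct cosets $H\gamma_i$.

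*Case 1: $\pi$ is ramified at a point $p$.* The stabilizer $I\le G$ of $p$ is cyclic and meets $H$ nontrivially. We claim that $|I|\le6$. This is automatic if $\widetilde X$ has genus one. In genus zero, $|I|>6$ would make $G$ cyclic or dihedral and $I\cap H$ normal, which is impossible.

Each $x_i=a_i\pi(p)$ is a branch point of $a_1\pi$. This cover has at most four branch points, since it is Galois and $g(\widetilde X)\le1$. The ramification index $e$ of $f$ at $x_i$ is at most $|I|/2\le3$.

At most $e$ of the maps $a_j$ send $\pi(p)$ to $x_i$. Indeed, in local coordinates in which $f$ is $t\mapsto t^e$, any two of them differ by an $e$-th root of unity. Hence $k\le12$.

*Case 2: $\pi$ is unramified and $g(C)=0$.* Then $\widetilde X=C\cong\mathbb P^1_K$, and $G$ is a Galois-stable subgroup of $\mathrm{PGL}_2(\overline K)$. Since $k\le|G|$, we may assume $|G|>12$.

Suppose that $G$ is cyclic or dihedral, and let $R$ be its largest cyclic subgroup. Then $R$ is Galois-stable, has index at most two, and meets every conjugate of $H$ trivially. The $a_i$ fall into at most two classes under precomposition with $R$. If $a_i=a_j\gamma$ with $\gamma\in R$, then $\gamma$ is unique, so it is defined over $K$. Thus $k\le2q(D)$, which equals $12$ for $D=1$.

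Otherwise $G$ is $A_4$, $S_4$ or $A_5$, so $k\le60\le6\tau(D)$. If $K=\mathbb Q$, consider the map $\gamma\mapsto\bar\gamma\gamma^{-1}$ on $G$, where the bar is complex conjugation. It sends each coset $H\gamma_i$ into $H$, because $a_1$ and $a_i$ are real. Its nonempty fibres are cosets of $G\cap\mathrm{PGL}_2(\mathbb R)$. Hence
$$k\le|G\cap\mathrm{PGL}_2(\mathbb R)|\le10.$$

*Case 3: $g(C)=1$.* Take a point of $C(K)$ as origin. Uniformizing $\widetilde X$, write
$$C=\mathbb C/\Gamma_C,\qquad X=\mathbb C/\Gamma_X,\qquad Z=\mathbb C/\Gamma_Z.$$
Here $\Gamma_C\le\Gamma_X\le\Gamma_Z$ are groups of affine maps, $\Gamma_C$ is a lattice of translations, and $a_1$ and $f$ are the natural projections. The linear parts of $\Gamma_X$ and $\Gamma_Z$ form groups of roots of unity $\mu_m\le\mu_{m'}$ with $m'\le6$.

Each $a_i$ is induced by an element $u\mapsto\zeta_iu+b_i$ of $\Gamma_Z$. Sort the $a_i$ into at most six classes according to the value of $\zeta_i^m$.

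Fix $a_j$, and let $\Theta\subset C$ be the finite group of translations preserving it. This group is defined over $K$. Let $a_i$ be in the same class as $a_j$. After composing with an element of $\Gamma_X$, we may assume $\zeta_i=\zeta_j$. Then $a_i(P)=a_j(P+t)$ for a torsion point $t$ of $C$. The map $a_i$ and the class of $t$ modulo $\Theta$ determine each other, so this class is $K$-rational. The class of $a_j$ therefore has at most
$$|(C/\Theta)(K)_{\rm tors}|\le\tau(D)$$
members, and $k\le6\tau(D)$.

Now let $K=\mathbb Q$. Scale $u$ so that the differential $du$ on $C$ is defined over $\mathbb Q$. Since $(du)^m$ is $\Gamma_X$-invariant, it equals $a_1^*\eta$ for a meromorphic $m$-differential $\eta$ on $X$. This $\eta$ is unique, so it is defined over $\mathbb Q$. From $a_i^*\eta=\zeta_i^m(du)^m$ we get $\zeta_i^m=\pm1$. So there are at most two classes, and $k\le32$.

If there is only one class, then $k\le16$. Suppose that there are two and that $X$ has genus zero. Then $m\ge2$ and $m'\ge2m\ge4$, so $C$ and each $C/\Theta$ have complex multiplication. An elliptic curve over $\mathbb Q$ with complex multiplication has at most six rational torsion points [O]. Hence $k\le12$. ∎

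## 5. Closing the gap over ℚ

For the sharp constants we must exclude non-special systems with $17\le k\le40$. Such systems exist over $\mathbb C$, so the argument has to use the ground field.

**Proposition 4.** *A minimal system over $\mathbb Q$ with $C(\mathbb Q)$ infinite and $k\ge17$ is special.*

*Proof.* Consider any counterexample. By Faltings' theorem $g(C)\le1$, so Proposition 2 applies. The right side of (2) is at most $2$, and $\kappa\ge17/2$.

### Step 1. Some $\sigma_z$ has a cycle on $W$ whose length is not divisible by $\rho_z$

Suppose not. Let $\theta:P\to Z$ be the Galois cover over $\mathbb C$ with $P\cong\mathbb P^1$ and ramification index $\rho_z$ over each $z$. Its group $\Pi$ is $A_4$, $S_4$ or $A_5$, for $\rho=3,4,5$ respectively.

Let $X'$ be the curve with function field $\mathbb C(X)\mathbb C(P)$. The cover $X'\to X$ is Galois with group $\Delta\le\Pi$. For $x\in f^{-1}(z)$, let $e_x$ be the ramification index of $f$ at $x$. By Abhyankar's lemma, $X'\to X$ has index $\nu_x=\mathrm{lcm}(e_x,\rho_z)/e_x$ over $x$. So
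$$\sum_x(1-1/\nu_x)=2-\chi(X')/|\Delta|\ge2-2/|\Delta|.$$

If $\rho_z\nmid j$, then by assumption $\sigma_z^j$ has no fixed point on $W$, so $\Phi(\sigma_z^j)$ counts its fixed points on $V$. The cycle of $\sigma_z$ corresponding to $x$ contributes to these terms of (2) a total of
$$e_x\Bigl(\frac1{e_x}-\frac1{\mathrm{lcm}(e_x,\rho_z)}\Bigr)=1-\frac1{\nu_x}.$$
The remaining terms of (2) contribute at least $\kappa\varepsilon\ge17/(4\rho)$. Hence $|\Delta|\le8\rho/17$. So either $\Delta=1$, or $|\Delta|=2$ and $\Pi=A_5$.

The function $z\mapsto\rho_z$ is invariant under complex conjugation, and it determines $\theta$ up to isomorphism. So the subfield
$$\mathbb C(X)\cap\mathbb C(P)=\mathbb C(P)^\Delta$$
of $\mathbb C(X)$ is stable under complex conjugation.

*Suppose $\Delta=1$.* Then $f=\theta h$ with $P$, $\theta$ and $h$ defined over $\mathbb R$. Since $P$ has real points, $P\cong\mathbb P^1_{\mathbb R}$. We have $ha_i=\gamma_iha_1$ for unique $\gamma_i\in\Pi$, and these are real by uniqueness. They therefore generate a cyclic or dihedral group $\Pi_0\ne\Pi$. The $\Pi_0$-invariant functions on $P$ contradict (M2).

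*Suppose $|\Delta|=2$.* An involution of $A_5$ fixes exactly one letter, so it lies in exactly one subgroup of index five. Thus $\mathbb C(P)^\Delta$ contains a unique extension of $\mathbb C(Z)$ of degree five. This gives a factorization $f=\psi h$ over $\mathbb R$, where $\psi$ has degree five and ramification types $(2,2,1)$, $(3,1,1)$, $(5)$.

The points of index $5$ and $3$ are unique, hence real. In suitable real coordinates $\psi$ is therefore a polynomial with
$$\psi'(x)=x^2Q(x),$$
where $Q$ is a real quadratic with two distinct roots at which $\psi$ takes the same value. These roots cannot be real, since $\psi$ would be strictly monotone between them. So $Q$ has constant sign, and $\psi$ is injective on $\mathbb P^1(\mathbb R)$.

The maps $ha_i$ thus agree on the infinite set $C(\mathbb R)$, so they are equal. This contradicts (M2) and completes Step 1.

### Step 2. For this $z$ we have $\rho_z=5$; moreover $\kappa<10$ and $n\ge25$

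Let $\ell$ be the cycle length found in Step 1, and put $\lambda=\mathrm{lcm}(\ell,\rho_z)\ge2\ell$. The proportion of residues modulo $o_z$ that are nonzero and divisible by $\rho_z$ or by $\ell$ is
$$\frac1{\rho_z}+\frac1\ell-\frac1\lambda-\frac1{o_z}\ \ge\ \frac1{\rho_z}+\frac1\ell-\frac2\lambda\ \ge\ \frac1{\rho_z}.$$
By (1) and (2), $\kappa\le2\rho_z$, which forces $\rho_z=5$. Then $\lambda=5\ell$, so the last inequality is strict and $\kappa<10$. By Lemma 1, $n\ge2k-\kappa>24$.

Note that the bound $n\ge25$ has now been proved for *every* counterexample.

### Step 3. A factorization of each $a_j$

Separated pairs exist, since $\kappa<k$. Take $B$ and $s$ from Lemma 1, working with the group $\widehat G$ over $\mathbb Q$. If $s\ge3$, then $\kappa\ge2k/3>10$. Hence
$$s=2,\qquad \|B\|=\kappa\in[17/2,\,10),\qquad\|N(B)\|=2\kappa.$$

Fix $j$. We construct maps $b:C\to Y$, $\beta:Y\to X$ and $h:Y\to Y_0$ over $\mathbb Q$, with $a_j=\beta b$ and $\deg\beta\le2$, such that one of the following holds:

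- **(i)** $\deg h=9$, and at least $8$ maps $b':C\to Y$ over $\mathbb Q$ satisfy $hb'=hb$;
- **(ii)** $\deg h\le19$, and at least $17$ maps $b':C\to Y$ over $\mathbb Q$ satisfy $hb'=hb$.

*Suppose $B\subset V$.* Then $|B|=9$, and the translates of $B$ define a map $h:X\to Y_0$ of degree $9$. Since $s=2$, there are exactly two distinct maps among the $ha_i$. Each arises from at most $9$ indices $i$, and so from at least $8$. Thus (i) holds with $Y=X$ and $b=a_j$.

*Suppose $B\subset W$.* The translates of $B$ define a map $p:C\to Y_0$, where $Y_0$ has degree $n/\kappa$ over $Z$. Let $Y_i$ be the normalization of the image of $(a_i,p):C\to X\times Y_0$. The corresponding $\widehat G$-set consists of the pairs $(a_i(w),B')$, where $B'$ is the translate of $B$ containing $w$. Hence
$$\deg(Y_i\to Y_0)=|a_i(B)|,\qquad\deg(Y_i\to X)=|a_i(B)|/\kappa.$$

Take $Y=Y_j$, with $b$ induced by $(a_j,p)$ and with $\beta,h$ the two projections. If $a_i(B)=a_j(B)$, then $(a_i,p)$ and $(a_j,p)$ have the same image. So each such $i$ gives a different map $b'$ with $hb'=p=hb$.

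The sets $a_i(B)$ are orbits of the stabilizer of $B$, so any two are equal or disjoint. Their sizes are integer multiples of $\kappa$, and their union $N(B)$ has size $2\kappa\le19$. In particular $\deg\beta\le2$. If all these sets are equal, then (ii) holds. Otherwise there are exactly two of them, each of size $\kappa=9$. For $w\in B$, each contains at most $9$, hence at least $8$, of the $k$ points $a_i(w)$. Then (i) holds.

### Step 4. Every ramification index of $a_j$ is prime to $5$

Since $\deg\beta\le2$, it suffices to prove this for $b$.

In case (i), eight of the nine conjugates of a primitive element of $\mathbb Q(Y)/\mathbb Q(Y_0)$ lie in $\mathbb Q(C)$, and hence so does the ninth. So $b$ factors as $C\to Y'\to Y$, where $\mathbb Q(Y')/\mathbb Q(Y_0)$ is Galois of degree divisible by $9$.

The curve $Y'$ has rational points, and no finite subgroup of $\mathrm{PGL}_2(\mathbb Q)$ has order divisible by $9$. So $Y'$ has genus one. Therefore $C\to Y'$ is unramified, and the Galois cover $Y'\to Y$ has ramification indices in $\{1,2,3,4,6\}$.

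In case (ii), the map $h$ and the maps $b'$ form a system of length at least $17$. In its minimal reduction, the map replacing $h$ has degree at most $19$, and the curve replacing $C$ has infinitely many rational points. By Step 2 this reduction is not a counterexample, so it is special. By Proposition 3, $Y$ does not have genus zero. So $Y$ and $C$ both have genus one, and $b$ is unramified.

### Conclusion

For $w\in W$, the ratio of the lengths of the $\sigma_z$-cycles through $w$ and $a_j(w)$ is a ramification index of $a_j$. By Step 4, the $5$-adic valuation of the cycle length takes the same value at the two ends of every edge. Since the graph is connected, this valuation is constant. But by Steps 1 and 2, $\sigma_z$ has a cycle of length $5$ and a cycle of length prime to $5$. This is a contradiction. ∎

## 6. Proofs of Theorems A and B

Suppose that infinitely many $z\in Z(K)$ have at least $k$ preimages in $X(K)$. Then the $k$-fold fibre power $X\times_Z\dots\times_ZX$ has infinitely many $K$-points with distinct coordinates. Some geometric component contains infinitely many of them, and is therefore defined over $K$.

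The normalization of this component, with its $k$ projections to $X$, is a system of length $k$. Pass to the minimal reduction. Then $C(K)$ is infinite, so $g(C)\le1$ by Faltings' theorem.

**Theorem B(1).** If the system is not special, then $k\le40$ by Theorem C. If it is special, Proposition 3 applies. In both cases $k\le c(D)$.

**Theorem A.** If $K=\mathbb Q$ and $k\ge17$, the system is special by Proposition 4. Proposition 3 then shows that $X$ does not have genus zero and that $k\le32$.

For sharpness, take an elliptic curve $E/\mathbb Q$ of positive rank with torsion group $T\cong\mathbb Z/2\times\mathbb Z/8$. Such curves exist [AM]. Consider the maps
$$E\to(E/T)/\{\pm1\}\qquad\text{and}\qquad E/\{\pm1\}\to(E/T)/\{\pm1\}.$$
The second is a rational function over $\mathbb Q$. For each non-torsion $P\in E(\mathbb Q)$, the set $\pm P+T$ gives $32$ rational points in one fibre of the first map, and $16$ in one fibre of the second.

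**Theorem B(2).** Suppose that the statement fails, and put $k=c(D)+1$. Then some geometric component of the $k$-fold fibre power contains infinitely many points with distinct coordinates, each defined over an extension of $K$ of degree at most $D$ over $\mathbb Q$.

Choose one of these points that does not lie over a branch point of $f$, and let $K'$ be its field. It is a smooth point of the fibre power. So the component is defined over $K'$, and its normalization $C$ has a $K'$-point. Take the minimal reduction over $K'$, which does not change $C$.

If this system is special, Proposition 3 gives $k\le c(D)$. Otherwise we use Frey's theorem [Fr]: a curve over a number field with a rational point and infinitely many points of degree at most $D$ has gonality at most $2D$. Theorem C(3) then gives $k\le504D$. Both conclusions contradict the choice of $k$. ∎

## 7. Proof of Theorem D

We may assume $L\ne\mathbb C(t)$. In this section, let $G$ be the Galois group of the normal closure of $LM/\mathbb C(t)$. Let $V$, $W$ and $\mathcal E$ be the sets of embeddings of $L$, $M$ and $LM$ into that closure.

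Restriction makes $\mathcal E$ the edge set of a bipartite graph on $V\sqcup W$. The group $G$ is transitive on edges, and the graph is connected because $L\cap M=\mathbb C(t)$. Vertices in $V$ have valency $\alpha=[LM:L]$, and vertices in $W$ have valency $\beta=[LM:M]\le\alpha$.

For $S\subset V$ put
$$\delta(S)=\sum_{w\in W}\min\bigl(|N(w)\cap S|,\ |N(w)\setminus S|\bigr).$$

**Claim.** *If $\emptyset\ne S\ne V$, then $\delta(S)\ge\alpha$.*

The function $\delta$ is invariant under $G$ and under taking complements. Each summand is a concave function of $|N(w)\cap S|$, so
$$\delta(S\cap S')+\delta(S\cup S')\le\delta(S)+\delta(S').$$
Among nonempty proper subsets minimizing $\delta$, choose $S$ of least size. Then $|S|\le|V|/2$. If a translate $S'$ meets $S$, then $S\cup S'\ne V$, so $S\cap S'$ is also a minimizer and $S'=S$. Thus $S$ is a block.

The stabilizer of $w$ is transitive on $N(w)$. So $N(w)$ is divided equally among the translates of $S$ that it meets, and by connectedness it meets at least two. Therefore $\delta(S)=\sum_w|N(w)\cap S|=\alpha|S|$. This proves the claim.

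For $\gamma\in G$, the number of edges with exactly one fixed endpoint is
$$\Psi(\gamma)=\alpha|V^\gamma|+\beta|W^\gamma|-2|\mathcal E^\gamma|\ \ge\ \delta(V^\gamma).$$
Let $z$ run over the branch points of $LM$, with inertia generators $\sigma_z$ of order $o_z$. As in (2),
$$\sum_z\frac1{o_z}\sum_{j\bmod o_z}\Psi(\sigma_z^j)=\alpha\chi(L)+\beta\chi(M)-2\chi(LM)\le\alpha\bigl(\chi(L)+2\bigr).$$

Let $z$ be a branch point of $L$. If $\sigma_z$ fixes a point of $V$, then at least half of its powers have a nonempty proper fixed set in $V$. By the claim, $z$ contributes at least $\alpha/2$ to the sum. So there are at most $8$ such points if $L$ has genus zero, and at most $4$ if $L$ has genus one.

Every other branch point of $L$ contributes at least $|V|/2$ to the total ramification $2|V|-\chi(L)$. There are at most $3$ of these in genus zero, and at most $4$ in genus one. The total is at most $11$ in both cases. ∎
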